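# Whitney's approximation theorem on Hilbert space beyond first order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on the approximation of a map together with its derivatives up to order $k\ge2$ on $\ell_2$. Every real $C^2$ function can be approximated by real-analytic functions in the fine $C^2$ topology. For every $k$ and every Banach target, a $C^k$ map can be approximated by real-analytic maps in the fine $C^k$ topology if its $k$-th derivative is locally Hölder, or merely has a suitable logarithmic modulus of continuity. Some such hypothesis is necessary: for every $k\ge2$, Whitney's theorem is false for Banach-valued $C^k$ maps on $\ell_2$, even if the approximants need only be $C^{k+1}$.

## 1. Introduction

All spaces are real and all derivatives are Fréchet derivatives. Let $U$ be an open subset of a Banach space $X$, and let $Y$ be a Banach space. A map $f\in C^k(U,Y)$ is *$C^k$-finely approximable* by a class of maps if, for every continuous $\varepsilon:U\to(0,\infty)$, some $g$ in the class satisfies
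$$\|D^jg(x)-D^jf(x)\|<\varepsilon(x)\qquad(x\in U,\ 0\le j\le k).$$
Whitney [11] proved that in finite dimensions every $C^k$ map is $C^k$-finely approximable by analytic maps.

### Previous results

- For $k=0$, Kurzweil [6] proved the theorem on separable spaces with a separating polynomial.
- For $k=1$, Moulis [7] obtained $C^\infty$ approximants on $c_0$ and $\ell_{2m}$, with arbitrary Banach targets. See [1, 4] for extensions and [2] for the first analytic result. Wang [10] recently obtained analytic approximants, with arbitrary Banach targets, on all spaces with a separating polynomial and an unconditional finite-dimensional decomposition.
- For $k\ge2$, the best result I know is Moulis's theorem of 1971 [7, Theorem 2]. On $\ell_2$, maps of class $C^{2k-1}$ are $C^k$-finely approximable by $C^\infty$ maps. This loses $k-1$ derivatives and does not cover real $C^2$ functions.

The analytic problem for general $k$ is the second question of Azagra, Fry and Keener [3]. It is recalled in [10].

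### New results

In Theorems A and B, $X$ is a Banach space with a separating polynomial and a countable unconditional finite-dimensional decomposition, and $U\subset X$ is open. Examples are $\ell_2$, $\ell_{2m}$ and $L_{2m}[0,1]$.

**Theorem A.** *Let $\dim Y<\infty$. Every $f\in C^2(U,Y)$ is $C^2$-finely approximable by real-analytic maps.*

*The same holds with $C^k$ in place of $C^2$ if every real polynomial of degree less than $k$ on $X$ is weakly sequentially continuous. In particular, it holds on $\ell_p$ for $p$ even and $k\le p$.*

The last assertion uses Pełczyński's theorem [9] that real polynomials of degree less than $p$ on $\ell_p$ are weakly sequentially continuous.

For $A>0$ put
$$\omega_A(t)=\bigl(1+\log_2^+(1/t)\bigr)^{-A}.$$
Let $C^k_A(X,Y)$ be the Banach space of $C^k$ maps that have bounded derivatives of orders $0,\dots,k$ and satisfy $\|D^kf(x)-D^kf(y)\|\le C\omega_A(\|x-y\|)$, with its natural norm.

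**Theorem B.** *Let $k\ge1$, let $A>k-1$, and let $Y$ be any Banach space. Suppose $f\in C^k(U,Y)$ and $D^kf$ locally has modulus of continuity $O(\omega_A)$. Then $f$ is $C^k$-finely approximable by real-analytic maps. In particular, this holds for every $f\in C^{k,\alpha}_{\rm loc}(U,Y)$ with $\alpha>0$.*

**Theorem C.** *Let $k\ge2$ and $0<A<1/2$. There are a separable Banach space $Y$, a map $f\in C^k_A(\ell_2,Y)$ and a number $\varepsilon>0$ with the following property. No $C^{k+1}$ map $g:B(0,\frac12)\to Y$ satisfies $\|D^jg-D^jf\|\le\varepsilon$ on $B(0,\frac12)$ for all $j\le k$.*

Together with the results above, Theorem C shows that the Banach-valued Whitney theorem on $\ell_2$ holds exactly for $k\le1$. For $k\ge2$, Theorems B and C show that the extra regularity required is a power of a logarithm.

Three questions are not settled here:

- real functions on $\ell_2$ that are only $C^k$, with $k\ge3$ and no assumption on the modulus;
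- the exponents $1/2\le A\le k-1$;
- nonseparable domains.

**Sources of ideas.** The tail cutoffs of Section 3 and the gluing in Lemma 3 go back to Moulis [7]. Lemma 2 adapts the weighted Gaussian kernels and the quotient device of [6, 3, 10] to order $k$. Symmetrization in growing dimension, as an obstruction to smoothing, goes back to Nemirovskii and Semenov [8].

## 2. Reduction to a local problem

In Sections 2–4, $X$ is as in Theorems A and B, and $k$ and $Y$ are fixed.

Let $P_n$ be the projection onto the first $n$ blocks, with $P_0=0$, and put $T_n=I-P_n$. Renorm $X$ so that multiplying the blocks by scalars $a_n$ is an operator of norm at most $\sup|a_n|$. We use two standard consequences of the existence of a separating polynomial; see [5, Chapter 5] and [10, §4.1]. The space $X$ is reflexive, and there is a $d$-homogeneous polynomial $Q$ with
$$\|x\|^d\le Q(x)\le C\|x\|^d .$$

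Let $\pi_1=Q,\pi_2,\pi_3,\dots$ list the polynomials $Q\circ T_n$ together with norm-one linear coordinates of all the blocks. Put $\pi^N=(\pi_1,\dots,\pi_N)$. The sets $(\pi^N)^{-1}(O)$, with $O\subset\mathbb R^N$ open, form a base for the topology of $X$. Indeed, if $Q(T_na)<\delta^d$, then
$$a\in\{x:\|P_n(x-a)\|<\delta,\ Q(T_nx)<\delta^d\}\subset B(a,3\delta).$$

Let $\mathcal P$ be the Banach space of continuous polynomials $X\to Y$ of degree at most $k$. We use three linear spaces of maps.

- For a Banach space $Z$, $\mathcal S(U,Z)$ consists of the maps that locally have the form $b\circ\pi^N$ with $b\in C^\infty(\mathbb R^N,Z)$.
- $\mathcal N(U)$ consists of the maps $x\mapsto B(x)(x)$ with $B\in\mathcal S(U,\mathcal P)$. It contains $\mathcal P$ and $\mathcal S(U,Y)$.
- $\mathcal A(U)$ consists of the maps that are $C^k$-finely approximable by $\mathcal N(U)$.

**Lemma 1.** *Every open cover of $U$ admits a locally finite partition of unity*
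$$\psi_i=\beta_i\prod_{j<i}(1-\beta_j),\qquad \beta_i=b_i\circ\pi^{N_i},\quad b_i\in C_c^\infty(\mathbb R^{N_i},[0,1]),$$
*with the following properties. Each $K_i=(\pi^{N_i})^{-1}(\operatorname{supp}b_i)$ is bounded and lies in a member of the cover. For each $x\in U$, some $b_j$ equals $1$ near $\pi^{N_j}(x)$. Each derivative of each $\psi_i$ is bounded.*

*Proof.* Using the base above, choose such a function $b$ at each point of $U$. Lindelöf's theorem selects a sequence of them. The sets $K_i$ are bounded because $\pi_1=Q$, and this bounds the derivatives. Finally, $\sum_{i\le n}\psi_i=1-\prod_{i\le n}(1-\beta_i)$, which equals $1$ near any given point when $n$ is large. ∎

**Lemma 2.** *Every map in $\mathcal A(U)$ is $C^k$-finely approximable by real-analytic maps.*

*Proof.* Write $|u|_k(x)=\sum_{j\le k}\|D^ju(x)\|/j!$. By Leibniz's rule this quantity is submultiplicative. The map that sends $x$ to the evaluation operator $\mathcal P\to Y$ at $x$ is a polynomial. It therefore suffices to approximate an arbitrary $B\in\mathcal S(U,Z)$.

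*Uniform approximation.* Apply Lemma 1 to a cover by sets on which $B$ factors through some $\pi^N$. Then $\psi_iB=u_i\circ\pi^{M_i}$, where $M_i\ge\max_{j\le i}N_j$ and
$$u_i=\gamma_i\,h_i\,b_i\prod_{j<i}(1-b_j)\in C_c^\infty(\mathbb R^{M_i},Z).$$
Here $B=h_i\circ\pi^{M_i}$ on $K_i$, and $\gamma_i$ is a cutoff equal to $1$ on $\pi^{M_i}(K_i)$. Define entire maps
$$v_i(\zeta)=c_i\lambda_i^{M_i/2}\int_{\mathbb R^{M_i}} u_i(w)\exp\Big(-\lambda_i\sum_{a\le M_i}2^{-a}(\zeta_a-w_a)^2\Big)\,dw,$$
where $c_i$ normalizes the Gaussian.

As $\lambda_i\to\infty$, each derivative of $v_i-u_i$ tends to $0$ uniformly on $\mathbb R^{M_i}$, even after multiplication by a polynomial. Also $|\pi^{M_i}(x)|\ge\|x\|^d$. So we can choose $\lambda_i$ such that
$$\sup_X|(v_i-u_i)\circ\pi^{M_i}|_k\le2^{-i},\qquad c_i\lambda_i^{M_i/2}\|u_i\|_{L^1}\le2^{-i}e^{\sqrt{\lambda_i}}.$$
Then $\widetilde B=\sum_iv_i\circ\pi^{M_i}$ satisfies $|\widetilde B-B|_k\le1$ on $U$.

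To see that $\widetilde B$ is analytic, put $\|w\|_\circ^2=\sum_a2^{-a}|w_a|^2$ and fix $x_0\in U$. Choose $j$ with $b_j=1$ near $\pi^{N_j}(x_0)$. There is then $\delta>0$ such that
$$\|w-\pi^{M_i}(x_0)\|_\circ\ge2\delta\qquad(i>j,\ w\in\operatorname{supp}u_i).$$
The $\pi_a$ have bounded degrees and norms. Hence, for $z$ in a fixed complex neighbourhood of $x_0$ and all $i$, the point $\zeta=\pi^{M_i}(z)$ satisfies $\|\zeta-\pi^{M_i}(x_0)\|_\circ\le\delta/2$. For $i>j$ and $w\in\operatorname{supp}u_i$ this gives
$$\operatorname{Re}\sum_a2^{-a}(\zeta_a-w_a)^2=\|\operatorname{Re}\zeta-w\|_\circ^2-\|\operatorname{Im}\zeta\|_\circ^2\ge2\delta^2.$$
Thus $\|v_i(\zeta)\|\le2^{-i}e^{\sqrt{\lambda_i}-2\delta^2\lambda_i}\le C_\delta2^{-i}$. The series converges uniformly on that neighbourhood, so its sum is holomorphic there.

*Fine approximation.* Let $\tau:U\to(0,\frac12]$ be continuous. Apply Lemma 1 to a cover by sets on which $\tau$ is bounded away from $0$. A combination of the $\psi_i$ with small enough positive coefficients is a function $\rho\in\mathcal S(U,\mathbb R)$ with $\rho>0$ and $|\rho|_k\le\tau$.

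By the first part there are analytic maps $a=1/\rho+e_1$ and $V=B/\rho+e_2$ with $|e_1|_k,|e_2|_k\le1$. Then $a>0$ and
$$\frac Va-B=\frac{\rho\,(e_2-e_1B)}{1+\rho e_1},\qquad\text{so}\qquad\Big|\frac Va-B\Big|_k\le2\tau\,(1+|B|_k).$$
Since $\tau$ is arbitrary, the lemma follows. ∎

**Lemma 3.** *Let $f\in C^k(U,Y)$. Suppose that for every $a\in U$ and $\eta>0$ there is an open set $V$, with $a\in V\subset U$, such that for every $\delta>0$ some $g\in\mathcal A(V)$ satisfies*
$$\|D^k(g-f)\|\le\eta,\qquad\|D^j(g-f)\|\le\delta\quad(j<k)\qquad\text{on }V.$$
*Then $f\in\mathcal A(U)$.*

*Proof.* Given $\varepsilon$, let $V_a$ correspond to $\eta_a=\varepsilon(a)/8$. Apply Lemma 1 so that $K_i\subset V_{a_i}\cap\{\varepsilon>\varepsilon(a_i)/2\}$.

Choose $g_i\in\mathcal N(V_{a_i})$ with $\|D^k(g_i-f)\|\le2\eta_{a_i}$. We may make the lower derivatives of $g_i-f$ so small that, in the Leibniz expansion of each $D^j(\psi_i(g_i-f))$ with $j\le k$, the terms other than $\psi_iD^k(g_i-f)$ total at most $2^{-i}\eta_{a_i}$.

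On $K_i$ we have $\eta_{a_i}<\varepsilon/4$. So $g=\sum\psi_ig_i\in\mathcal N(U)$ satisfies $\|D^j(g-f)\|\le3\varepsilon/4$ for $j\le k$. ∎

In particular, membership in $\mathcal A$ is a local property. It is preserved by restriction and by uniform $C^k$ limits.

Call $\Psi:X\to X$ *elementary* if it locally has the form $b\circ\pi^N$, where $b$ is smooth with values in a finite-dimensional subspace. If $\Psi$ is elementary and $f$ is $C^k$ near $\Psi(V)$, then
$$f\circ\Psi\in\mathcal A(V).\tag{1}$$
To see this, mollify $f$ locally on that subspace and apply Lemma 3.

## 3. Delayed cutoffs and the proof of Theorem A

Fix $\theta\in C^\infty(\mathbb R,[0,1])$ with $\theta=1$ on $(-\infty,\frac14]$ and $\theta=0$ on $[\frac12,\infty)$. Given $r>0$ and integers $0\le m_0<m_1<\cdots$, put
$$z(x)=\sum_{n\ge0}\theta\Big(\frac{Q(T_nx)}{r^d}\Big)(P_{m_{n+1}}-P_{m_n})x,\qquad\Phi(x)=x-z(x).\tag{2}$$
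When the tail of $x$ beyond $n$ is small, $\Phi$ discards coordinates, but only those beyond $m_n$. The estimates do not depend on this delay.

**Lemma 4.** *The map $\Phi$ is elementary, $\|z\|\le r$, and $\|D^jz\|\le C_jr^{1-j}$ with $C_j$ independent of $r$ and $(m_n)$. If $n$ is the least index with $Q(T_nx_0)<r^d$, then $\|T_nx_0\|<r$, and $P_{m_n}\Phi=P_{m_n}$ near $x_0$.*

*Proof.* We have $\|T_ix\|\le\|T_Nx\|$ for $i\ge N$, and $T_Nx_0\to0$. So near $x_0$ all but finitely many coefficients in (2) equal $1$, and $\Phi$ is elementary.

The coefficients with index $i<n$ vanish near $x_0$, which gives the last assertion. Since $m_i\ge i$, near $x_0$ we therefore have $z(x)=M(a(T_nx),T_nx)$, where
$$a(u)=\big(\theta(Q(T_iu)/r^d)\big)_{i\ge n}\in\ell_\infty,\qquad M(a,u)=\sum_{i\ge n}a_i(P_{m_{i+1}}-P_{m_i})u.$$
The bilinear map $M$ has norm at most $1$. On $\|u\|<r$, the $j$-th derivative of every coordinate of $a$ is bounded by $C_jr^{-j}$, for every $j$. By Taylor's formula, $a$ is a smooth map into $\ell_\infty$ with the same bounds. Leibniz's rule completes the proof. ∎

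*Proof of Theorem A.* We may assume $Y=\mathbb R$. The hypothesis on polynomials is automatic for $k=2$.

For each real polynomial $p$ of degree less than $k$, we claim that $p\circ P_m\to p$ uniformly on bounded sets. Otherwise $|p(P_mx_m)-p(x_m)|\ge c>0$ along a subsequence, with $(x_m)$ bounded. By reflexivity we may assume $x_m\to x$ weakly. Then $P_mx_m\to x$ weakly as well, contradicting weak sequential continuity.

The operators $p\mapsto p\circ P_m$ are uniformly bounded. Hence the convergence is uniform over compact sets of such polynomials.

Fix $a\in U$ and $\eta>0$. After subtracting the Taylor polynomial of degree $k$ at $a$, we may assume that $\|D^kf\|\le\eta$ on a ball $B(a,2s)\subset U$. Let $V=B(a,s)$ and $0<r<s/2$.

Let $J_y$ be the Taylor polynomial of $f$ of degree $k-1$ at $y$. For each $n$, the polynomials $J_y$ with $y\in P_nX\cap\overline B(a,3s/2)$ form a compact set. So we can choose an increasing sequence $(m_n)$ such that, for all these $y$,
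$$\|D^j(J_y-J_y\circ P_{m_n})\|\le\eta r^{k-j}\quad\text{on }B(a,2s)\qquad(j\le k).\tag{3}$$
Define $\Phi$ by (2). By (1), $g=f\circ\Phi$ belongs to $\mathcal A(V)$.

Fix $x_0\in V$ and let $n$ be as in Lemma 4. Put $y=P_nx_0$ and $h=f-J_y\circ P_{m_n}$. Both $x_0$ and $\Phi(x_0)$ lie within $2r$ of $y$. Taylor's formula and (3) therefore give $\|D^jh\|\le C\eta r^{k-j}$ at both points, for $j\le k$.

Since $P_{m_n}\Phi=P_{m_n}$ near $x_0$, we have
$$g-f=h\circ\Phi-h\quad\text{near }x_0.$$
Moreover $\|D^i\Phi\|\le Cr^{1-i}$ for $1\le i\le k$. The chain rule now gives
$$\|D^j(g-f)(x_0)\|\le C\eta r^{k-j}\qquad(j\le k),$$
where $C$ depends only on $X$ and $k$. As $r$ is arbitrarily small, Lemma 3 gives $f\in\mathcal A(U)$. Lemma 2 finishes the proof. ∎

## 4. Proof of Theorem B

We expand $f$ by Taylor's formula about a locally finite-dimensional base point. To avoid losing derivatives, we replace each derivative in the tail direction by a sum of finite differences, one for each dyadic piece of the tail. Each replacement costs one logarithm.

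Let $z_m,\Phi_m$ be given by (2) with $r=r_m=2^{-m}$ and the undelayed sequence $0,1,2,\dots$. Put
$$v_m=z_m-z_{m+1}=\Phi_{m+1}-\Phi_m.$$
Each $v_m$ is elementary, and
$$\|D^jv_m\|\le C_jr_m^{1-j},\qquad\sum_{m\ge n}v_m=z_n,\qquad v_{m+n}(r_nx)=r_nv_m(x).$$

Choose $c_0,\dots,c_k$ such that $\sum_bc_bp(b)=p'(0)$ for all one-variable polynomials of degree at most $k$. For $F:X\times X\to Y$ define
$$L_mF(x,y)=\sum_{b=0}^kc_bF\big(x,y+bv_m(x)\big),\qquad\mathcal L_n=\sum_{m\ge n}L_m.$$
Since $\sum c_b=0$, the series converges when $F$ is locally Lipschitz in $y$. For fixed $x$, these operators commute with translations in $y$. If $F$ is a polynomial of degree at most $k$ in $y$, then
$$\mathcal L_nF(x,y)=\partial_yF(x,y)[z_n(x)].\tag{4}$$

We use the elementary estimates $\omega_A(Ct)\le C'\omega_A(t)$ and
$$(\rho/r)\,\omega_A(r)\le C\omega_A(\rho)\qquad(\rho\le r).$$

**Lemma 5.** *If $A>1$, then $\mathcal L_n:C^k_A(X\times X,Y)\to C^k_{A-1}(X\times X,Y)$ is bounded.*

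*Proof.* Let $\|F\|\le1$ and write $\omega=\omega_A$. Constants may depend on $n$. Fix a point $p_0$, let $J$ be the Taylor polynomial of $F$ of degree $k$ there, and put $F_0=F-J$. Then $D^kF_0$ has modulus $\omega$, and
$$\|D^jF_0(p)\|\le\rho^{k-j}\omega(\rho),\qquad\rho=\|p-p_0\|,\quad j\le k.$$

Let $\Pi_m$ be the Taylor polynomial of $L_mF_0$ of degree $k$ at $p_0$. The maps $\gamma(x,y)=(x,y+bv_m(x))$ move points by $O(r_m)$ and satisfy $\|D^i\gamma\|\le C_ir_m^{1-i}$ for $i\ge1$. The chain rule gives
$$\|D^j\Pi_m(p_0)\|\le Cr_m^{k-j}\omega(r_m).\tag{5}$$
For $\rho\le r_m$ it also gives
$$\|D^kL_mF_0(p)-D^kL_mF_0(p_0)\|\le C\omega(\rho)+C\frac\rho{r_m}\omega(r_m)\le C\omega(\rho).\tag{6}$$
The first term comes from the variation of $D^kF_0\circ\gamma$. The second comes from the variation of the other factors in the chain rule, all of which are differentiable.

Since $A>1$, (5) shows that $\sum_{m\ge n}\Pi_m$ converges to a polynomial whose derivatives at $p_0$ are bounded independently of $p_0$.

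Let $p=(x,y)$ with $0<\rho\le r_n$, and choose $N>n$ with $r_N<\rho\le2r_N$. By (6),
$$\sum_{n\le m<N}\|L_mF_0(p)-\Pi_m(p)\|\le CN\rho^k\omega(\rho).$$
For $m\ge N$, estimate (5) and Taylor's formula at $p$ give
$$\|\Pi_m(p)\|\le C\rho^k\omega(r_m),\qquad\|L_mF_0(p)-\partial_yF_0(p)[v_m(x)]\|\le Cr_m^k\omega(r_m).$$
The linear terms sum to $\partial_yF_0(p)[z_N(x)]$, whose norm is at most $\rho^k\omega(\rho)$. Altogether,
$$\Big\|\mathcal L_nF_0(p)-\sum_{m\ge n}\Pi_m(p)\Big\|\le C\rho^kN^{1-A}\le C\rho^k\omega_{A-1}(\rho).$$

By (4), $\mathcal L_nJ$ has derivatives up to order $k+1$ bounded on $B(p_0,1)$, independently of $p_0$. So for each $p_0$ there is a polynomial $\Pi^{p_0}$ of degree at most $k$, with uniformly bounded derivatives at $p_0$, such that
$$\|\mathcal L_nF(p)-\Pi^{p_0}(p)\|\le C\rho^k\omega_{A-1}(\rho)\qquad(\rho\le r_n).$$

We finish with the usual converse of Taylor's theorem. If $\|p_1-p_0\|=\rho\le r_n/2$, then the polynomial $\Pi^{p_1}-\Pi^{p_0}$ is $O(\rho^k\omega_{A-1}(\rho))$ on $B(p_1,\rho)$. Therefore
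$$\|D^j\Pi^{p_1}(p_1)-D^j\Pi^{p_0}(p_1)\|\le C\rho^{k-j}\omega_{A-1}(\rho).$$
It follows that the bounded maps $G_j(p)=D^j\Pi^p(p)$ satisfy $G_0=\mathcal L_nF$ and $DG_j=G_{j+1}$ for $j<k$, and that $G_k$ has modulus $C\omega_{A-1}$. ∎

From now on we identify $f:X\to Y$ with the map $(x,y)\mapsto f(y)$.

**Lemma 6.** *Let $f\in C^k_A(X,Y)$ and let $0\le j<A$ be an integer. There are numbers $\epsilon_n\to0$ such that, for every $p_0=(x_0,y_0)$,*
$$\|D^i\mathcal L_n^j(f-J)(p_0)\|\le\epsilon_nr_n^{k-i}\qquad(i\le k),$$
*where $J$ is the Taylor polynomial of $f$ of degree $k$ at $y_0$.*

*Proof.* Put $F_n(p)=r_n^{-k}(f-J)(r_np)$. The scaling relation for $v_m$ gives
$$\mathcal L_n^j(f-J)(r_np)=r_n^k\,\mathcal L_0^jF_n(p).$$
Near $p_0/r_n$, the right side depends only on the values of $F_n$ in a ball of fixed radius about $p_0/r_n$. Multiply $F_n$ by a translate of a fixed smooth bump that equals $1$ on this ball and has bounded derivatives. Such a bump is obtained from $\theta$ and $Q$.

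Choose $A'$ with $j<A'<A$. The $k$-jet of $F_n$ vanishes at $p_0/r_n$. For bounded $t$, the modulus of $D^kF_n$ is at most
$$C\omega_A(r_nt)\le C(1+n)^{A'-A}\omega_{A'}(t).$$
So the product has norm $O((1+n)^{A'-A})$ in $C^k_{A'}$. Apply Lemma 5 for $\mathcal L_0$ a total of $j$ times, and scale back. ∎

**Lemma 7.** *Let $A>k-1$, $f\in C^k_A(X,Y)$ and $0\le j<k$. For every $n$ and every elementary $\Psi$, the map $x\mapsto\mathcal L_n^jf(x,\Psi(x))$ belongs to $\mathcal A(X)$.*

*Proof.* We use induction on $j$, simultaneously for all $f$, $n$ and $\Psi$. The case $j=0$ is (1).

Let $j\ge1$. We work on a neighbourhood $V$ of a given point on which $\Psi$ has bounded derivatives up to order $k$ and takes values in a finite-dimensional subspace $E$.

Mollify $f$ in the directions of $E$. The mollifications are bounded in $C^k_A$ and converge to $f$ uniformly with their derivatives up to order $k$. Hence they converge in $C^k_{A'}$ for every $A'<A$. By Lemmas 5 and 3, it suffices to prove membership in $\mathcal A(V)$ when $f$ is replaced by a mollification. We may thus assume that $D^jf|_E$ is $C^\infty$ with bounded derivatives.

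For $N>n$, expand
$$\mathcal L_n^j=\Big(\mathcal L_N+\sum_{n\le m<N}L_m\Big)^j .$$
This shows that $\mathcal L_n^jf(x,\Psi(x))-\mathcal L_N^jf(x,\Psi(x))$ is a finite linear combination of maps $\mathcal L_N^if(x,\Psi'(x))$. Here $i<j$, and $\Psi'$ is $\Psi$ plus a finite linear combination of the $v_m$, so $\Psi'$ is elementary. By induction the difference belongs to $\mathcal A(V)$.

The map
$$h_N(x)=D^jf(\Psi(x))\big[(x-\Phi_N(x))^j\big]$$
belongs to $\mathcal N(V)$. It therefore suffices to show that $\mathcal L_N^jf(x,\Psi(x))-h_N(x)$ tends to $0$ uniformly in $C^k$ on $V$.

Fix $x_0\in V$, and let $J$ be the Taylor polynomial of $f$ of degree $k$ at $\Psi(x_0)$. By (4), the difference equals
$$\mathcal L_N^j(f-J)(x,\Psi(x))+u(x)[z_N(x)^j],\qquad u=(D^jJ-D^jf)\circ\Psi.$$
By Lemma 6, the $k$-jet of the first term at $x_0$ is $O(\epsilon_N)$.

The $k$-jet of $u$ at $x_0$ is bounded uniformly in $x_0$, and the derivatives of $u$ of order at most $k-j$ vanish there. So each nonzero Leibniz term in the $k$-jet of $u[z_N^j]$ has at most $j-1$ derivatives on $z_N^j$. Each such term is $O(r_N)$. ∎

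*Proof of Theorem B.* Fix $a\in U$ and $\eta>0$. To verify the hypothesis of Lemma 3 at $a$, subtract the Taylor polynomial of degree $k$ at $a$ and multiply by a bump equal to $1$ near $a$. We may then assume that $f\in C^k_A(X,Y)$ and $\|D^kf\|\le\eta$ on some ball $B(a,2s)$. Put
$$g_n(x)=\sum_{j<k}\frac1{j!}\,\mathcal L_n^jf(x,\Phi_n(x)).$$
By Lemma 7, $g_n\in\mathcal A(X)$.

Let $r_n<s$ and $x_0\in B(a,s)$. Let $J$ be the Taylor polynomial of $f$ of degree $k$ at $y_0=\Phi_n(x_0)$. By (4) and the identity $x=\Phi_n(x)+z_n(x)$,
$$g_n(x)-f(x)=\sum_{j<k}\frac1{j!}\mathcal L_n^j(f-J)(x,\Phi_n(x))+(J-f)(x)-\frac1{k!}D^kf(y_0)[z_n(x)^k].$$
Lemma 6, Taylor's formula and Lemma 4 bound the three terms. They give
$$\|D^i(g_n-f)(x_0)\|\le\big(C\eta+o(1)\big)\,r_n^{k-i}\qquad(i\le k),$$
uniformly in $x_0$, with $C$ depending only on $X$ and $k$. Lemmas 3 and 2 finish the proof. ∎

## 5. Proof of Theorem C

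The counterexample is the evaluation map into the dual of a function space. An approximant to it is a linear smoothing operator. We identify a coefficient of this operator that is nonzero at unit scale and vanishes on any ball where the $(k+1)$-st derivative is bounded. We then show that its nonvanishing propagates to a sequence of balls shrinking to a point.

### 5.1. The map

Fix $k\ge2$ and $0<A<\frac12$, and write $\omega=\omega_A$. For a real function $u$ on the open unit ball of a Hilbert space, put
$$\|u\|_*=\max_{j\le k}\sup\|D^ju\|+\sup_{x\ne y}\frac{\|D^ku(x)-D^ku(y)\|}{\omega(\|x-y\|)}.$$
With constants independent of the dimension,
$$\|uv\|_*\le C\|u\|_*\|v\|_*,\qquad \|u\|_*\le C\max_{j\le k+1}\sup\|D^ju\|.$$

Let $H=\ell_2$, and let $Z$ be the Banach space of $C^k$ functions on its open unit ball with $\|u\|_*<\infty$. Consider the evaluation map $x\mapsto\delta_x\in Z^*$. Taylor's formula holds uniformly over $\|u\|_*\le1$. It shows that this map is $C^k$ with bounded derivatives, and that its $k$-th derivative has modulus $\omega$.

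Multiply it by a smooth radial bump that equals $1$ on $B(0,\frac12)$ and is supported in $B(0,\frac34)$. Call the result $f$, and let $Y\subset Z^*$ be the closed span of its range. Then $Y$ is separable and $f\in C^k_A(H,Y)$.

Suppose that $g\in C^{k+1}(B(0,\frac12),Y)$ satisfies $\|D^j(g-f)\|\le\varepsilon\le1$ for $j\le k$. We derive a contradiction when $\varepsilon$ is small. The linear operator $Su(x)=\langle g(x),u\rangle$ satisfies
$$\|D^j(Su-u)\|\le\varepsilon\|u\|_*,\qquad\|D^jSu\|\le2\|u\|_*\qquad(j\le k)\tag{7}$$
on $B(0,\frac12)$.

### 5.2. Averaging at infinity

Write $H$ as an orthogonal sum $\bigoplus_{d\ge2}H_d$ with $\dim H_d=d$, and fix a free ultrafilter on the integers. For $d_1<\dots<d_n$, let $(w_i,w_i')$ be independent Haar-distributed orthonormal pairs in $H_{d_i}$. They define an isometry
$$W:(\mathbb R^2)^n\to H,\qquad W\big((a_i,b_i)_i\big)=\sum_i(a_iw_i+b_iw_i').$$

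Let $\mathbf E$ denote expectation followed by the iterated ultrafilter limit $\lim_{d_1}\cdots\lim_{d_n}$, the limit in $d_n$ being taken first.

All integrands below are bounded and Lipschitz in $W$, uniformly in the dimensions. For fixed $d_1,\dots,d_i$, the first $i$ pairs range over a compact set, so the inner limits are uniform in these pairs. Thus $\mathbf E$ may be computed by first freezing the first $i$ pairs and applying $\mathbf E$ to the others.

A *base* is a pair $(x,\phi)$ with $\|x\|<\frac14$ and $\phi\in Z$. Given a base and $G\in C^\infty((\mathbb R^2)^n)$, put
$$\Sigma G(\zeta)=\mathbf E\;S\big[\phi\cdot(G\circ W^*)\big](x+W\zeta),\qquad|\zeta|<\tfrac14.$$
By (7), the $\zeta$-derivatives of the integrand up to order $k$ are bounded by $C\|G\|_*$. The constant depends on $\phi$ but not on $n$. Since $k\ge2$, the function $\Sigma G$ is $C^1$. Its derivative may be computed under $\mathbf E$ and is $C\|G\|_*$-Lipschitz.

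For $u\in C^\infty(\mathbb R^n)$, take $G((a_i,b_i)_i)=u(a_1,\dots,a_n)$ and put
$$\Lambda u(t)=\Sigma G\big((t_1,0),\dots,(t_n,0)\big).$$
If $u$ does not depend on its $i$-th variable and $t_i=0$, that variable can be deleted without changing $\Lambda u(t)$.

For $\psi\in C^\infty(\mathbb R^n)$, regard $\psi(s)\sigma$ as a function of $(s,\sigma)\in\mathbb R^{n+1}$ and put
$$\Theta\psi(t)=\partial_{n+1}\Lambda[\psi(s)\sigma](t,0).$$
We write $\Theta_{x,\phi}$ when the base needs to be shown.

**Lemma 8.** *For unit vectors $e_i\in\mathbb R^2$,*
$$\Sigma G(t_1e_1,\dots,t_ne_n)=\Lambda\big[s\mapsto G(s_1e_1,\dots,s_ne_n)\big](t).\tag{8}$$
*For $u\in C^\infty(\mathbb R^{n+1})$,*
$$\partial_{n+1}\Lambda u(t,0)=\Theta\big[\partial_{n+1}u(\cdot,0)\big](t).\tag{9}$$

*Proof.* By rotation invariance of each pair, we may assume $e_i=(1,0)$ in (8). The evaluation point then does not involve the vectors $w_i'$.

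Put $G_0((a_i,b_i)_i)=G((a_i,0)_i)$. For $\|y\|<1$, unit vectors $h_l$ and $j\le k+1$,
$$\big|D^j\big((G-G_0)\circ W^*\big)(y)[h_1,\dots,h_j]\big|\le C_G\sum_i\Big(|\langle y,w_i'\rangle|+\sum_l|\langle h_l,w_i'\rangle|\Big).$$
Given $w_i$, the mean of $|\langle h,w_i'\rangle|$ is at most $\|h\|/\sqrt{d_i-1}$. So the average of $(G-G_0)\circ W^*$ over the $w_i'$ has $Z$-norm $O(d_1^{-1/2})$. Since $S$ is linear and satisfies (7), this proves (8).

Let $\ell(u)$ be the left side of (9). It is linear in $u$ and continuous for $\|\cdot\|_*$. Let $G$ correspond to $u$ as in the definition of $\Lambda$, and let $|c|\le1$. Differentiate $\Sigma G$ in its last $\mathbb R^2$-variable at $0$, in the two directions $(c,\pm\sqrt{1-c^2})$. By (8), both derivatives equal $\ell\big(u(s,c\sigma)\big)$. The mean of the two directions is $c\,(1,0)$, so
$$\ell\big(u(s,c\sigma)\big)=c\,\ell(u).$$
Differentiating at $c=0$ gives (9). ∎

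Fix $\chi\in C^\infty(\mathbb R,[0,1])$, supported in $[-1,1]$ and equal to $1$ near $0$. Write $\Delta_hv(t)=v(t+h)-v(t)$.

The next lemma is the key estimate. A factor $s_1^k$ in the test function converts the $C^k$ bound (7) into bounds of orders $0$, $1$ and $2$, with only a logarithmic loss.

**Lemma 9.** *Fix a base $(x,\phi)$, a function $\psi=s_1^k\psi_0$ with $\psi_0\in C^\infty(\mathbb R^n)$, and a point $t^0\in\mathbb R^n$ with $|t^0|<r\le\frac14$. For $u\in C^\infty(\mathbb R^M)$ put*
$$Ru(t)=\Lambda[\psi(s)u(\sigma)](t^0,t),\qquad t\in\mathbb R^M,\quad|t|<r-|t^0|.$$
*Suppose that $0<\rho\le1$ and $\|D^iu\|\le\rho^{-i}$ for $0\le i\le k+1$. Then*
$$|\Delta_h^jRu|\le\frac C{\omega(\rho)}\Big(\frac{|h|}\rho\Big)^j\qquad(j=0,1,2).\tag{10}$$
*If $D^{k+1}g$ is bounded on $B(x,r)$, then also*
$$|\Delta_hRu|\le C'|h|/\omega(\rho).\tag{11}$$
*The constants are independent of $M$, $\rho$ and $u$.*

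*Proof.* Fix $j\in\{0,1,2\}$. On $(\mathbb R^2)^{n+M}$ let
$$G=a_1^j\,b_1^{k-j}\chi(b_1/\rho)\,\psi_0(a_1,\dots,a_n)\,u(a_{n+1},\dots,a_{n+M}).$$
On the unit ball, $\|D^iG\|\le C\rho^{k-j-i}$ for $i\le k+1$. Since $\min(1,t/\rho)\le C\omega(t)/\omega(\rho)$, it follows that
$$\|G\|_*\le C\rho^{-j}/\omega(\rho).$$

Rotate the first variable by putting
$$\Gamma(\vartheta,t)=\Sigma G\big(t_1^0(\cos\vartheta,\sin\vartheta),(t_2^0,0),\dots,(t_n^0,0),(t_1,0),\dots,(t_M,0)\big).$$
By (8), $\Gamma(\vartheta,t)$ is the value at $(t^0,t)$ of $\Lambda$ applied to
$$\sin^{k-j}\!\vartheta\,\cos^j\!\vartheta\;s_1^k\,\chi(s_1\sin\vartheta/\rho)\,\psi_0(s_1\cos\vartheta,s_2,\dots,s_n)\,u(\sigma).$$
Hence $\Gamma(\vartheta,t)=\vartheta^{k-j}\big(Ru(t)+o(1)\big)$ as $\vartheta\to0$.

On the other hand, the bound on the $k$-th derivatives of the integrand gives
$$|\Delta_\vartheta^{k-j}\Delta_h^j\Gamma(0,t)|\le C\|G\|_*\,|\vartheta|^{k-j}|h|^j,$$
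where $\Delta_\vartheta$ acts on the first variable and $\Delta_h$ on the second. Divide by $|\vartheta|^{k-j}$ and let $\vartheta\to0$. The left side tends to $(k-j)!\,|\Delta_h^jRu(t)|$, which proves (10).

Under the additional hypothesis, the $(k+1)$-st derivatives of the integrand are also $O(\|G\|_*)$. Take the function $G$ for $j=0$ and apply the same argument to $\Delta_\vartheta^k\Delta_h\Gamma$. This gives (11). ∎

### 5.3. Active bases

Call a base $(x,\phi)$ *$r$-active* if $\|x\|+2r\le\frac14$ and
$$\Theta_{x,\phi}\psi(t^0)\ne0$$
for some $n$, some $\psi=s_1^k\psi_0$ with $\psi_0\in C^\infty(\mathbb R^n)$, and some $t^0$ with $|t^0|<r$.

**Step 1. If $\varepsilon$ is small, the base $(0,1)$ is $\frac18$-active.**

Take $n=1$, $\psi=s^k$ and $t^0=\frac1{16}$. Then $\Theta\psi(t^0)=\mathbf E\,D(Su)(t^0w_1)[w_2]$, where $u=\langle\cdot,w_1\rangle^k\langle\cdot,w_2\rangle$. By (7),
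$$|\Theta\psi(t^0)-16^{-k}|\le C\varepsilon,$$
with $C$ depending only on $k$ and $A$. We fix $\varepsilon<16^{-k}/C$.

**Step 2. If $D^{k+1}g$ is bounded on $B(x,r)$, then $(x,\phi)$ is not $r$-active.**

Apply Lemma 9 with $M=1$ and $u(\sigma)=\sin(\sigma/\rho)$. By (9), $(Ru)'(0)=\Theta\psi(t^0)/\rho$. So (11) gives
$$|\Theta\psi(t^0)|\le C'\rho/\omega(\rho),$$
which tends to $0$ with $\rho$.

**Step 3. If $(x,\phi)$ is $r$-active, there is an $r/2$-active base $(x',\phi')$ with $\|x'-x\|<r$.**

Suppose not. Take $\psi$ and $t^0$ as in the definition, normalized so that $\Theta\psi(t^0)=1$, and let $R$ be as in Lemma 9.

Regard $\psi$ as a function of $(s,\sigma)\in\mathbb R^{n+m}$ that is independent of $\sigma$. Then $\Theta\psi(t^0,t)$ equals $1$ at $t=0$, and it is Lipschitz in $t$ with a constant independent of $m$. So there is $r_0$, with $0<r_0<\min(r-|t^0|,r/2)$, such that
$$\Theta\psi(t^0,t)\ge\tfrac12\qquad(t\in\mathbb R^m,\ |t|\le r_0,\ m\ge0).\tag{12}$$

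*Cutoffs in the new variables have no effect.* Let $\chi_i=\chi(\sigma_i/\kappa_i)$ with arbitrary $\kappa_i>0$. We claim that, for $|t|\le r_0$,
$$\Theta\Big[\psi\prod_{i\le m}\chi_i\Big](t^0,t)=\Theta\psi(t^0,t).\tag{13}$$
Write
$$\prod_{i\le m}\chi_i-1=\sum_{i\le m}(\chi_i-1)\prod_{l<i}\chi_l .$$
In the $i$-th term, freeze the first $n+i-1$ pairs. Its contribution to (13) becomes
$$\mathbf E\;\Theta_{x',\phi'}[\chi_i-1](t_i,\dots,t_m),$$
where
$$x'=x+\sum_{l\le n}t_l^0w_l+\sum_{l<i}t_lw_{n+l},$$
$$\phi'=\phi\cdot\psi\big(\langle\cdot,w_1\rangle,\dots,\langle\cdot,w_n\rangle\big)\prod_{l<i}\chi\big(\langle\cdot,w_{n+l}\rangle/\kappa_l\big).$$
Here $\|x'-x\|<r$, so $\|x'\|+r\le\frac14$. Also $|(t_i,\dots,t_m)|<r/2$, and $\chi_i-1$ is $\sigma_i^k$ times a smooth function. Since $(x',\phi')$ is not $r/2$-active, the contribution vanishes. This proves (13).

*A bounded test function with a large image.* For a large integer $M$, put $\alpha_m=r_0M^{-m}$ and define on $\mathbb R^M$
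$$u_m(\sigma)=\sin\Big(\frac{\sigma_m}{\alpha_m}\Big)\prod_{i<m}\chi\Big(\frac{\sigma_i}{\alpha_{i+1}}\Big),\qquad u=\sum_{m=1}^Mu_m .$$
Since $\sum_{i\le m}\alpha_i^{-1}\le2\alpha_m^{-1}$, Leibniz's rule gives $\|D^iu_m\|\le C\alpha_m^{-i}$ for $i\le k+1$. Hence $\|D^iu\|\le C\alpha_M^{-i}$ for $1\le i\le k+1$.

We also have $|u|\le2$. Indeed, given $\sigma$, consider the first index $m$, if any, with $|\sigma_m|>\alpha_{m+1}$. All later terms vanish, and each earlier term has modulus at most $1/M$.

By (10) there is $C_1$, independent of $M$, such that $K=C_1/\omega(\alpha_M)\ge1$ satisfies
$$|Ru|\le K,\qquad|\Delta_h^jRu_m|\le K(|h|/\alpha_m)^j\quad(j=1,2).\tag{14}$$
Moreover $K\le C(M\log M)^A$. Since $A<\frac12$, we can choose $M$ so that
$$M>16K^2.\tag{15}$$

Put $t_m=\alpha_m/(4K)$ and $t=(t_1,\dots,t_M)$, so that $|t|\le r_0$. Consider
$$q_m(\tau)=Ru_m(t_1,\dots,t_{m-1},\tau,0,\dots,0).$$
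We have $q_m(0)=0$, by the oddness of the sine and the symmetry $w_{n+m}\mapsto-w_{n+m}$. By (9), (13) and (12),
$$q_m'(0)\ge\frac1{2\alpha_m}.$$
By (14), $q_m'$ is $K\alpha_m^{-2}$-Lipschitz and $Ru_m$ is $K\alpha_m^{-1}$-Lipschitz. Finally, $|(t_{m+1},\dots,t_M)|\le2t_m/M$. Therefore
$$Ru_m(t)\ge\frac{t_m}{2\alpha_m}-\frac{Kt_m^2}{2\alpha_m^2}-\frac{2Kt_m}{M\alpha_m}=\frac1{8K}-\frac1{32K}-\frac1{2M}\ge\frac1{16K}.$$
Summing over $m$ and using (15), we get $Ru(t)\ge M/(16K)>K$. This contradicts (14) and proves Step 3.

**Conclusion.** Steps 1 and 3 produce bases $(x_i,\phi_i)$, $i\ge0$, that are $2^{-i-3}$-active and satisfy $\|x_{i+1}-x_i\|<2^{-i-3}$. The points $x_i$ converge to some $x_\infty$ with $\|x_\infty\|\le\frac14$.

The derivative $D^{k+1}g$ is continuous at $x_\infty$, so it is bounded on $B(x_i,2^{-i-3})$ for large $i$. This contradicts Step 2, and Theorem C is proved. ∎
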